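\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\psig}{\mathrm{P}\Sigma}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Sym}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Invariant measures and finite orbits]{The invariant measures of $\Aut(\F_n)$ and the finite orbits of $\IA_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

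\begin{document}

\begin{abstract}
Let $\F_n$ be a free group of rank $n\ge 3$. In every dimension, each
$\Aut(\F_n)$--invariant probability measure and each compact invariant
set in the complex character variety of $\F_n$ is shown to be carried by
the unitary characters. A semisimple representation whose orbit under
the Torelli group $\IA_n$ is finite is shown to be virtually abelian.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F_n$ be the free group on $x_1,\dots,x_n$. Moving $n$ points in the
plane, or $n$ unlinked circles in $3$--space, produces automorphisms of
$\F_n$. This places the pure braid group and the group of loops in a chain
\[
P_n<\psig_n<\IA_n<\Aut(\F_n),
\]
where $\IA_n$ is the kernel of the action on $H_1(\F_n)$. Jensen,
McCammond and Meier computed the cohomology ring of $\psig_n$, and closed
their paper by asking what the smaller groups reveal about the cohomology
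of the poorly understood group $\IA_n$ \cite{JMM}. Here we use the bottom
of the chain to study the representation theory of the top. All four
groups act on the variety $\X_d$ of characters of representations
$\F_n\to\GL_d(\C)$, and a linear representation of $\IA_n$ or
$\Aut(\F_n)$, restricted to the inner automorphisms, gives a fixed point.
We ask where in $\X_d$ the orbits can fail to escape to infinity.

The argument has two steps. Recurrence under Nielsen moves forces the
elements of every proper free factor to have eigenvalues of modulus one
(Section~\ref{sec:factor}). We then regard $\F_n$ as the fundamental group
of a punctured plane and move one puncture. The least energy $E$ of an
equivariant map makes $1/(1+E)$ superharmonic (Section~\ref{sec:energy}).
When two punctures collide the surface splits into two proper free
factors, so $E$ tends to zero, and Liouville's theorem shows that $E$
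vanishes identically (Section~\ref{sec:pinch}). The passage to $\IA_n$ is
made in Section~\ref{sec:IA}.

\begin{mainthm}
Let $n\ge 3$ and $d\ge 1$.
\begin{enumerate}
\item Every $\Aut(\F_n)$--invariant Borel probability measure on $\X_d$ is
supported on the characters of unitary representations. Every relatively
compact $\Aut(\F_n)$--orbit consists of such characters.
\item A semisimple representation $\F_n\to\GL_d(\C)$ whose character has a
finite $\IA_n$--orbit has virtually abelian image.
\end{enumerate}
\end{mainthm}

\begin{maincor}
Let $n\ge3$ and let $\Gamma$ have finite index in $\IA_n$. Then
$\Gamma\cap\Inn(\F_n)$ has virtually solvable image in every
finite-dimensional complex representation of $\Gamma$.
\end{maincor}

\begin{rem}
The closest earlier results need $n$ to be large compared with $d$.
Cantat, Dupont and Martin-Baillon \cite{CDM} classify, for large $n$, the
invariant measures on representations into a compact group, and they treat
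compact and finite orbits for noncompact targets in the same regime.
Part~(1) reduces the classification of invariant measures on $\X_d$ to the
compact case, for all $n\ge 3$. Landesman and Litt \cite{LL} show that a
finite $\Aut(\F_n)$--orbit forces finite image when
$d<\sqrt{\lfloor n/2\rfloor+1}$. In arbitrary dimension, Formanek and
Procesi \cite{FP} and Avni and Gelander \cite{AG} control primitive
elements and proper free factors. The conclusion of the Corollary was
conjectured for the much larger group $\Aut(\F_n)$ by Formanek--Zelmanov
and Lubotzky (see \cite[Conjecture 5.1]{Ge} and \cite[\S9.2]{GL}).
\end{rem}

\begin{rem}
Neither part moves further down the chain. The group $\IA_n$ fixes every
one-dimensional character, unitary or not. Since $\psig_2=\Inn(\F_2)$, the
group $\psig_n$ fixes the character of every representation that kills
$x_3,\dots,x_n$. Part~(2) also fails for $n=2$, where
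$\IA_2=\Inn(\F_2)$. We do not decide whether $\psig_n$ is linear.
\end{rem}

\section{$P_n$, $\IA_n$ and the variety $\X_d$}\label{sec:background}

We collect the notation and standard facts used below. The letter $C$
denotes constants that may change from line to line.

For $g\in\GL_d(\C)$ let $\|g\|$ be the larger of the operator norms of $g$
and $g^{-1}$. For a representation $\rho$ of a free group with a chosen
basis, let $\|\rho\|$ be the maximum of $\|\rho(x)\|$ over that basis.
Points of $\X_d$ correspond to conjugacy classes of semisimple
representations. A subset of $\X_d$ is relatively compact exactly when its
points have representatives of bounded norm \cite{Ne}. These may be taken
semisimple, since passing to the diagonal blocks in an orthonormal basis
adapted to a composition series does not increase the norm.

\begin{defn}
A matrix is \emph{distal} if its eigenvalues have modulus one, and
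\emph{quasi-unipotent} if they are roots of unity. A representation is
distal, or quasi-unipotent, if every matrix in its image is.
\end{defn}

By Burnside's theorem an irreducible group with bounded traces is bounded.
Hence a representation is distal if and only if it has the character of a
unitary representation. The next lemma makes these facts effective.

\begin{lem}\label{lem:conj}
Fix $k$, $d$ and $R\ge1$. There is a constant $C$ with the following
property. If $\sigma\colon\F_k\to\GL_d(\C)$ has the character of a
representation of norm at most $R$, and $T\ge\max(2,\|\sigma\|)$, then some
$g$ satisfies
\[
\|g\|\le T^C\quad\text{and}\quad\|g\sigma g^{-1}\|<R+1/T .
\]
\end{lem}

\begin{proof}
The set $S$ of such $\sigma$ is closed and semialgebraic. The closure of
the conjugacy class of $\sigma\in S$ contains a semisimple representation
of norm at most $R$. So some $g$ satisfies the second inequality, and the
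same $g$ works near $\sigma$. Let $\phi(T)$ be the supremum, over the
compact set $\{\sigma\in S:\|\sigma\|\le T\}$, of the infimum of $\|g\|$
over such $g$. Then $\phi$ is finite, nondecreasing and semialgebraic, so
it has polynomial growth \cite[\S2.6]{BCR}.
\end{proof}

Let $\Sym=\GL_d(\C)/U(d)$, with base point $o$. This is a simply connected
symmetric space of nonpositive curvature, so its distance function is
convex. Also $\mathrm{dist}(o,go)$ is comparable to $\log\|g\|$. For distal
$\sigma$, Lemma~\ref{lem:conj} with $R=1$ therefore gives a point $p$ with
\begin{equation}\label{eq:almost}
\mathrm{dist}(o,p)\le C\log T,\qquad
\mathrm{dist}(p,\sigma(x)p)\le C/T\ \text{ for each basis element }x.
\end{equation}
We extend the metric $\ip{\,}{}$ and the curvature tensor $\mathsf R$
complex multilinearly. A complexified tangent space is then the space of
all $d\times d$ matrices, with $\bar U=U^*$ and
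$\mathsf R(U,V)W=-[[U,V],W]$. Consequently
\begin{equation}\label{eq:curv}
\ip{\mathsf R(U,V)\bar U}{\bar V}=\tr\bigl([U,V][U,V]^*\bigr)\ge0 .
\end{equation}

Finally we describe the braids that we use. Put $q_i=i-2$ for
$2\le i\le n$, and let $B=\C\setminus\{q_2,\dots,q_n\}$. For $s\in B$ let
$\Sigma_s=B\setminus\{s\}$. Identify $\pi_1(\Sigma_{-1/4})$ with $\F_n$ in
the usual way: $x_1$ encircles $s$, $x_i$ encircles $q_i$, the circle
$|z|=1/2$ represents $x_1x_2$, and $x_1\cdots x_n$ encircles $\infty$. The
two sides of the circle $|z|=1/2$ have fundamental groups
\[
A_1=\langle x_1,x_2\rangle\quad\text{and}\quad
A_2=\langle x_1x_2,x_3,\dots,x_n\rangle .
\]
Because $n\ge3$, \emph{both are proper free factors}. A point $\tilde s$ of
the universal cover $\tilde B$ determines an identification of
$\pi_1(\Sigma_s)$ with $\F_n$, up to conjugacy. Deck transformations change
this identification by elements of $P_n$.

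\section{Restricting to a free factor}\label{sec:factor}

Given a decomposition $\F_n=A*\langle t\rangle$ and $w\in A$, let
$\lambda_w$ be the automorphism that fixes $A$ and sends $t$ to $wt$. Every
proper free factor lies in such an $A$. We begin with a form of the
argument of Formanek and Procesi \cite{FP} (compare Gersten \cite{Gs}).

\begin{lem}\label{lem:FP}
Let $\rho$ be semisimple, and suppose that its character has a finite
$\IA_n$--orbit. Then $\rho$ is quasi-unipotent on $[A,A]$ for every proper
free factor $A$.
\end{lem}

\begin{proof}
We may assume $\F_n=A*\langle t\rangle$. Let $w\in[A,A]$, so that
$\lambda_w\in\IA_n$. After replacing $w$ by a power, there is a matrix $L$
that commutes with $\rho(A)$ and satisfies
$L\rho(t)L^{-1}=\rho(w)\rho(t)$. Thus $\rho(t)$ conjugates $L$ to
$\rho(w)^{-1}L$.

Let $(l_i,\mu_i)$ be the joint eigenvalues of $L$ and $\rho(w)$, and let
$\phi\colon\C^*\to\Q$ be any homomorphism. Then
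\[
\sum(\phi(l_i)-\phi(\mu_i))^2=\sum\phi(l_i)^2 .
\]
Each generalized eigenspace of $L$ is $A$--invariant, so $\rho(w)$ has
determinant one on it. Hence $\sum\phi(l_i)\phi(\mu_i)=0$, and every
$\phi(\mu_i)$ vanishes. As $\phi$ was arbitrary, the $\mu_i$ are roots of
unity.
\end{proof}

For an infinite orbit there is no intertwiner $L$. We replace its
eigenvalues by the growth rates of a sequence of norms.

\begin{defn}
A representation $\rho$ is \emph{recurrent} if, for all $A$, $t$ and $w$ as
above, the characters of $\rho\circ\lambda_w^k$, $k\ge 1$, have a bounded
subsequence.
\end{defn}

\begin{prop}\label{prop:recurrent}
A recurrent representation is distal on every proper free factor.
\end{prop}

\begin{proof}
Write $\F_n=A*\langle t\rangle$. We first claim that
\begin{equation}\label{eq:det}
\bigl|\det\rho(a)|_U\bigr|=1
\quad\text{for all $a\in A$ and all $A$--invariant $U\subset\C^d$.}
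\end{equation}
The logarithm of the left side is a homomorphism $\ell\colon A\to\R$. Let
$b$ be a basis element of $A$. Since $n\ge3$ there is another one, $a$.
Recurrence for the move $a\mapsto ba$ bounds the eigenvalues of
$\rho(b^ka)^{\pm1}$ along a subsequence. So $k\ell(b)+\ell(a)$ is bounded
along it, and $\ell(b)=0$. This proves \eqref{eq:det}.

Now fix $w\in A$, and let $k$ run through a subsequence provided by
recurrence for $\lambda_w$. We have $\|\rho\circ\lambda_w^k\|\le C^k$. By
Lemma~\ref{lem:conj} there are $g_k$ with $\|g_k\|\le C^k$ that conjugate
$\rho\circ\lambda_w^k$ into a bounded set. Put $|v|_k=|g_kv|$. With respect
to these norms, the following operators are bounded uniformly in $k$:
\begin{itemize}
\item each fixed element of the algebra spanned by $\rho(A)$;
\item the operators $\rho(w^kt)^{\pm1}$.
\end{itemize}
The first item includes the projections onto the generalized eigenspaces
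$V_\mu$ of $\rho(w)$. So, after changing the norms by a bounded factor, we
may assume that the $V_\mu$ are orthogonal for every $|\cdot|_k$ and for a
fixed Hermitian norm $|\cdot|_0$.

Choose a basis $e_1^k,\dots,e_d^k$ that is orthonormal for $|\cdot|_0$ and
orthogonal for $|\cdot|_k$, with $e_i^k\in V_{\mu_i}$. Along a further
subsequence,
\[
e_i^k\to e_i\quad\text{and}\quad\tfrac1k\log|e_i^k|_k\to\alpha_i\in\R .
\]
Put $m_i=\log|\mu_i|$. If $a\in A$ and $\alpha_i>\alpha_j$, then the
$e_i^k$--coordinate of $\rho(a)e_j^k$ is at most $C|e_j^k|_k/|e_i^k|_k$,
which tends to zero. So for every $\alpha$ the span of
$\{e_i:\alpha_i\le\alpha\}$ is $A$--invariant. By \eqref{eq:det} we get
$\sum_{\alpha_i\le\alpha}m_i=0$ for every $\alpha$, and therefore
$\sum\alpha_im_i=0$.

We compute in two ways the exponential growth rates of the singular values
of the norm $v\mapsto|\rho(w)^kv|_k$ relative to $|\cdot|_0$. By the second
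item this norm is uniformly equivalent to $v\mapsto|\rho(t)^{-1}v|_k$, so
the rates are the $\alpha_i$. By the first item and the binomial theorem,
the $\pm k$th powers of the unipotent part of $\rho(w)$ have
$|\cdot|_k$--norm polynomial in $k$, so the rates are the $\alpha_i+m_i$.
Thus
\[
\sum\alpha_i^2=\sum(\alpha_i+m_i)^2=\sum\alpha_i^2+\sum m_i^2,
\]
and every $m_i$ is zero.
\end{proof}

\section{Varying the energy}\label{sec:energy}

Fix $\rho$ and $\tilde s\in\tilde B$. The \emph{energy} of a
$\rho$--equivariant, locally Lipschitz map $f$ from the universal cover of
$\Sigma_s$ to $\Sym$ is the conformally invariant integral
\[
\int_{\Sigma_s}|f_z|^2=\tfrac14\int_{\Sigma_s}|df|^2 .
\]
Let $E(\rho,\tilde s)$ be the infimum of these energies. By mollification,
smooth maps give the same infimum. A $K$--quasiconformal change of domain
multiplies energy by at most $K$. So if $E(\rho,\cdot)$ is finite somewhere
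it is finite everywhere, and the functions
\[
u_\rho=\frac{1}{1+E(\rho,\cdot)}\colon\tilde B\to[0,1]
\]
form an equicontinuous family. The goal of this section is the following.

\begin{prop}\label{prop:super}
If $E(\rho,\cdot)$ is finite, then $u_\rho$ is superharmonic.
\end{prop}

For closed surfaces, Toledo proved that energy is plurisubharmonic
\cite{To}, and Kim, Wan and Zhang proved that its reciprocal is
plurisuperharmonic \cite{KWZ}. We adapt their computation, handling the
punctures through Dirichlet problems. Give each end of $\Sigma_s$ conformal
coordinates $(r,\theta)\in[1,\infty)\times\R/\Z$.

\begin{lem}\label{lem:ends}
Let $h$ be a smooth equivariant map of finite energy. Then
$E(\rho,\tilde s)$ is the infimum of the energies of the maps that agree
with $h$ for all large $r$.
\end{lem}

\begin{proof}
Let $f$ have finite energy. The function $\delta=\mathrm{dist}(f,h)$ on
$\Sigma_s$ has finite Dirichlet integral, so Hardy's inequality gives
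$\int\delta^2/r^2<\infty$ on each end. Let $f_k$ equal $f$ for $r\le k$ and
$h$ for $r\ge2k$, and interpolate along geodesics, linearly in $r$, in
between. By convexity of the distance, the energy of $f_k$ on $\{r\ge k\}$
is at most
\[
C\int_{r\ge k}\bigl(|df|^2+|dh|^2+\delta^2/r^2\bigr),
\]
and this tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
We work near a point $\tilde s$. Choose a smooth compactly supported
function $\chi$ that is $1$ near $s$ and $0$ near each $q_i$. For small
$\tau\in\C$, the map $z\mapsto z+\tau\chi(z)$ is a diffeomorphism
$\Sigma_s\to\Sigma_{s+\tau}$ that is conformal near the punctures. Its
Beltrami coefficient
\[
\mu=\frac{\tau\chi_{\bar z}}{1+\tau\chi_z}=\tau\nu+O(\tau^2)
\]
is holomorphic in $\tau$. Pulled back to $\Sigma_s$, the energy on
$\Sigma_{s+\tau}$ is
\begin{equation}\label{eq:energy}
\int\frac{(1+|\mu|^2)|f_z|^2-\mu\ip{f_z}{f_z}
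-\bar\mu\ip{f_{\bar z}}{f_{\bar z}}}{1-|\mu|^2}.
\end{equation}

Fix $h$ as in Lemma~\ref{lem:ends}. For large $k$, remove the regions $r>k$
to obtain a compact surface. On it, \eqref{eq:energy} has a unique
equivariant minimizer $f^\tau$ with the boundary values of $h$, and
$f^\tau$ is smooth up to the boundary. (This is Hamilton's solution of the
Dirichlet problem \cite{Ha}, for sections of a flat bundle; see also
\cite{Co}.) The Jacobi operator with Dirichlet conditions is positive, so
$f^\tau$ is smooth in $\tau$ by the implicit function theorem. Let
$e(\tau)$ be its energy. We claim that
\begin{equation}\label{eq:main}
e_{\tau\bar\tau}\ge0\quad\text{and}\quad
e\,e_{\tau\bar\tau}\ge2|e_\tau|^2 .
\end{equation}
The family has the same form when recentered at another value of $\tau$, so
it suffices to check this at $\tau=0$.

Write $f=f^0$ and $W=\partial_\tau f^\tau|_{\tau=0}$. The field $W$
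vanishes on the boundary. Put
\[
(U,V)=\int\ip{U}{\bar V},\qquad\xi=\nu f_z,\qquad
\eta=\nabla_{\bar z}W,\qquad\beta=(\xi,\eta).
\]
Since $f^\tau$ is critical, only the variation of $\mu$ contributes to the
first derivative of $e$:
\[
e_\tau=\int\mu_\tau\bigl(-\ip{f^\tau_z}{f^\tau_z}
+2\bar\mu|f^\tau_z|^2+O(|\tau|^2)\bigr).
\]
Hence at $\tau=0$ we have
\begin{equation}\label{eq:derivs}
e_\tau=-(\xi,f_{\bar z}),\qquad
e_{\tau\bar\tau}=2(\xi,\xi)-2\beta .
\end{equation}

For a vector field $V$ along $f^\tau$ that vanishes on the boundary,
integration by parts gives
$\int\ip{\nabla_zV}{f^\tau_{\bar z}}=\int\ip{\nabla_{\bar z}V}{f^\tau_z}$.
The Euler--Lagrange equation for \eqref{eq:energy} therefore reads
\[
\int\Bigl(\ip{\nabla_zV}{f^\tau_{\bar z}}-\mu\ip{\nabla_zV}{f^\tau_z}
-\bar\mu\ip{\nabla_{\bar z}V}{f^\tau_{\bar z}}\Bigr)=O(|\tau|^2).
\]
Take a smooth family of such $V$ with $V=\bar W$ at $\tau=0$. Setting
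$\tau=0$ gives $(f_{\bar z},\eta)=0$. Now apply $\partial_\tau$ at
$\tau=0$. The term containing $\nabla_z\nabla_\tau V$ vanishes because $f$
is critical, and we are left with
\[
(\eta,\eta)+\int\ip{\mathsf R(W,f_z)\bar W}{f_{\bar z}}=\beta .
\]
By \eqref{eq:curv}, $\beta$ is real and $\beta\ge(\eta,\eta)$. Let $\xi'$
be the component of $\xi$ orthogonal to $f_{\bar z}$. Then
$\beta=(\xi',\eta)$, so Cauchy--Schwarz gives $\beta\le(\xi',\xi')$.
Because $(f_{\bar z},f_{\bar z})=e$, we have
\[
e\cdot\bigl((\xi,\xi)-(\xi',\xi')\bigr)=|(\xi,f_{\bar z})|^2 .
\]
Together with \eqref{eq:derivs}, this proves \eqref{eq:main}.

The energy $c$ of $h$ on the removed regions does not depend on $\tau$. By
\eqref{eq:main}, the function $1/(1+c+e)$ is superharmonic. By
Lemma~\ref{lem:ends}, these functions increase to $u_\rho$ as $k\to\infty$.
\end{proof}

\section{Pinching a curve}\label{sec:pinch}

Call a representation, or its character, \emph{pinchable} if it is distal
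on $A_1$ and on $A_2$. For $0<\epsilon<1/4$ we regard $-\epsilon$ as the
point of $\tilde B$ reached from $-1/4$ along the real axis.

\begin{lem}\label{lem:pinch}
For each $R$, we have $E(\rho,-\epsilon)\to0$ as $\epsilon\to0$, uniformly
over pinchable $\rho$ with $\|\rho\|\le R$.
\end{lem}

\begin{proof}
We use one construction repeatedly. Suppose a cylinder $I\times\R/\Z$ has
monodromy $g$, and $c\colon I\to\Sym$ is a path. For $0\le\theta\le1$, send
$(r,\theta)$ to the point a fraction $\theta$ of the way along the geodesic
from $c(r)$ to $gc(r)$, and extend equivariantly. By convexity this map has
energy at most
\begin{equation}\label{eq:cyl}
\int_I\bigl(|c'|^2+\mathrm{dist}(c,gc)^2\bigr)\,dr .
\end{equation}

Cut $\Sigma_{-\epsilon}$ into three kinds of pieces: the neck
$2\epsilon\le|z|\le1/2$, the ends, and two compact surfaces $Q_1$ and $Q_2$
with fundamental groups $A_1$ and $A_2$. The neck is a cylinder of length
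$T=\frac1{2\pi}\log\frac1{4\epsilon}$, and the $Q_i$ can be chosen
conformally independent of $\epsilon$. For large $T$, \eqref{eq:almost}
provides points $p_1$ and $p_2$, within $C\log T$ of $o$, such that the
generators of $A_i$ move $p_i$ by at most $C/T$. All constants depend only
on $n$, $d$ and $R$.

\emph{The compact pieces.} Fix a decomposition of $Q_i$ into triangles in
which each boundary circle is a single edge. Map the vertices of the
universal cover equivariantly to the orbit $\rho(A_i)p_i$. Map the edges to
geodesics, and fill in the triangles by coning. The Lipschitz constant is
at most $C/T$, so the energy is at most $C/T^2$. Each boundary circle is
now mapped as in the cylinder construction. The point used is within
$C\log T$ of $o$, and the monodromy moves it by at most $C/T$.

\emph{The neck.} Join the two boundary points by a geodesic of constant
speed. Displacement is convex, so \eqref{eq:cyl} is at most
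$C(\log T)^2/T$.

\emph{The ends.} The monodromy $g$ of an end is distal, and it moves the
boundary point $p$ by at most $C/T$. Apply \eqref{eq:almost} to the cyclic
group generated by $g$, with base point $p$ and parameter $T_j=2^jT$, for
$j\ge0$. This gives points $p^j$, within $C\log T_j$ of $p$, that $g$ moves
by at most $C/T_j$. Follow the broken geodesic $p,p^0,p^1,\dots$, spending
time $T_j$ on the segment that ends at $p^j$. Then \eqref{eq:cyl} is at
most
\[
C\sum_j(\log T_j)^2/T_j\le C(\log T)^2/T .
\]

The pieces fit together, so $E(\rho,-\epsilon)\le C(\log T)^2/T$.
\end{proof}

\begin{lem}\label{lem:zero}
If $E(\rho,\tilde s)=0$, then $\rho$ is distal.
\end{lem}

\begin{proof}
Represent $w\in\F_n$ by an immersed closed curve in $\Sigma_s$, and thicken
it to an immersed annulus. By Cauchy--Schwarz, a map of energy $e$ sends
some core curve of the annulus to a path of length at most $C\sqrt e$.
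Hence $\rho(w)$ has points of arbitrarily small displacement, and so its
eigenvalues have modulus one.
\end{proof}

The next result uses only the pure braid group. (The maximum principle is
applied to energy on covers of moduli space in a similar way in
\cite{Ts}.)

\begin{prop}\label{prop:braid}
If a $P_n$--invariant probability measure $m$ on $\X_d$ is carried by
pinchable characters, then it is carried by unitary characters. Likewise, a
relatively compact $P_n$--invariant set $\Omega$ of pinchable characters
consists of unitary characters.
\end{prop}

\begin{proof}
Represent each character by a semisimple $\rho$. In the two cases, define
\[
v=\int u_\rho\,dm\qquad\text{or}\qquad v=\inf_{\Omega}u_\rho .
\]
The integral makes sense: the set of characters with
$E(\rho,\tilde s)<a$ is the image of a Borel set of pairs $(\rho,f)$ with
$f$ smooth, so it is analytic and hence measurable.

By equicontinuity, $v$ is continuous. By Lemma~\ref{lem:pinch} and
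Proposition~\ref{prop:super}, it is superharmonic. By $P_n$--invariance it
descends to $B$. A bounded superharmonic function on a finitely punctured
plane is constant.

Lemma~\ref{lem:pinch} shows that $v(-\epsilon)\to1$, using dominated
convergence in the first case and uniformity in the second. Thus
$v\equiv1$. So $E(\rho,\tilde s)=0$ for almost every $\rho$, respectively
for every $\rho$, and Lemma~\ref{lem:zero} applies.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (1)]
There are only countably many automorphisms $\lambda_w$. By Poincar\'e
recurrence, almost every character for an invariant probability measure is
recurrent. Every point of a relatively compact orbit is also recurrent. By
Proposition~\ref{prop:recurrent} these characters are pinchable, and
Proposition~\ref{prop:braid} finishes the proof.
\end{proof}

\section{Computing the finite orbits of $\IA_n$}\label{sec:IA}

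A finite $\IA_n$--orbit need not be pinchable, since Lemma~\ref{lem:FP}
says nothing about the generators. We will approximate it, in the Zariski
topology, by orbits with quasi-unipotent generators. To analyze those we
need to work at the finite places as well, and for this we use the
Katzarkov--Eyssidieux reduction in the following form.

\begin{thm}[{\cite[Theorem H]{CDY}, \cite[Theorem 2.2]{DY}}]\label{thm:KE}
Let $Y$ be a smooth complex quasi-projective variety, $K$ a non-archimedean
local field, and $\psi\colon\pi_1(Y)\to\GL_N(K)$ a representation. There is
a morphism $\kappa$ from $Y$ to a quasi-projective variety such that, for
each connected Zariski closed $Z\subset Y$, the following are equivalent:
\begin{enumerate}
\item $\pi_1(Z)$ has bounded image under $\psi$;
\item the fundamental group of the normalization of each irreducible
component of $Z$ has bounded image;
\item $\kappa(Z)$ is a point.
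\end{enumerate}
\end{thm}

In the next proof, the use of a reducible fiber goes back to Katzarkov and
Ramachandran \cite{KR}. Finiteness is deduced from unitarity and
integrality, as in \cite{LL}.

\begin{prop}\label{prop:finite}
Let $\rho$ be semisimple and quasi-unipotent on $A_1$ and $A_2$, and suppose
that its character has a finite $P_n$--orbit. Then $\rho$ has finite image.
\end{prop}

\begin{proof}
The hypotheses pass to irreducible summands, so assume $\rho$ is
irreducible. They are also preserved by field automorphisms of $\C$. By
Proposition~\ref{prop:braid}, every Galois conjugate of $\rho$ is
unitarizable. Hence the eigenvalues of $\rho$ are algebraic numbers all of
whose conjugates have modulus one, and we may take $\rho$ to be defined
over a number field $K$. The groups $\rho(A_i)$ are finitely generated
linear torsion groups, so they are finite by Schur's theorem.

It suffices to show that $\rho$ is bounded at each finite place of $K$. For
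then its eigenvalues are roots of unity, by Kronecker's theorem, and
Schur's theorem applies again. Since $\det\rho$ has finite order, it is
enough to bound the adjoint representation $\mathrm{Ad}\,\rho$.

\emph{Extending to the total space.} Let
$X=\{(s,z):s\in B,\ z\in\Sigma_s\}$, so that $\F_n$ is normal in
$\pi_1(X)$. Let $\Pi\supset\F_n$ be a normal subgroup of finite index in
$\pi_1(X)$ that fixes the character of $\rho$. By Schur's lemma,
$\mathrm{Ad}\,\rho$ extends to a homomorphism
\[
\psi\colon\Pi\to\mathrm{PGL}_d(K)\subset\GL_{d^2}(K).
\]
Let $\bar X$ be the blow-up of $(B\cup\{0\})\times\mathbb P^1$ at $(0,0)$.
The complement of $X$ in $\bar X$ has normal crossings. It consists of
$n+1$ disjoint sections and the fiber $D_1\cup D_2$ over $0$, where $D_1$
is the exceptional curve.

Let $U_i$ be a tubular neighborhood of $D_i$. The image $G_i$ of
$\pi_1(U_i\cap X)$ in $\pi_1(X)$ is generated by $A_i$ and a meridian
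$\gamma_i$ of $D_i$ that commutes with $A_i$. At the node we have
$\gamma_1\gamma_2^{-1}=(x_1x_2)^{\pm1}$. Choose $N\ge 1$ such that
$\rho(x_1x_2)^N=1$ and both $\gamma_i^N$ lie in $\Pi$. Conjugation by
$\gamma_i^N$ then preserves $\rho$ on both $A_1$ and $A_2$, so
$\psi(\gamma_i^N)=1$. Therefore $\psi(G_i\cap\Pi)$ is finite. The same
argument, applied to the other points in the orbit of $\rho$, covers the
conjugates of $G_i$. The meridians of the sections are conjugate into the
$A_i$. So every local fundamental group along $\bar X\setminus X$ is
conjugate into $G_1$ or $G_2$.

\emph{Filling in.} By Selberg's lemma there is a finite-index subgroup
$\Pi'<\Pi$ with $\psi(\Pi')$ torsion-free. Thus $\psi$ kills the
intersection of $\Pi'$ with every conjugate of $G_i$. Let $X'\to X$ be the
corresponding cover. Let $Y\supset X'$ be a resolution of the normalization
of $\bar X$ in $X'$. All meridians of $Y\setminus X'$ are killed by $\psi$,
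so $\psi|_{\Pi'}$ factors through $\pi_1(Y)$.

Let $Y\to B'\to B\cup\{0\}$ be the Stein factorization, and let $Z$ be a
fiber of $Y\to B'$ lying over $0$. Each irreducible component of $Z$ maps
into some $D_i$, so it lies in a component $U'$ of the preimage of $U_i$.
Since $\pi_1(U'\cap X')$ surjects onto $\pi_1(U')$, the representation
$\psi$ is trivial on $\pi_1(U')$.

Now apply Theorem~\ref{thm:KE} at a finite place of $K$. We have verified
condition (2) for $Z$, so $\kappa$ contracts $Z$. The pullback of an ample
line bundle has the same degree on every fiber of the proper flat map
$Y\to B'$, so $\kappa$ contracts every fiber. A general fiber contains a
finite cover of $\Sigma_s$. Hence $\psi$ is bounded on a finite-index
subgroup of $\F_n$, and so on $\F_n$.
\end{proof}

For the rest of the section, fix a semisimple $\rho$ whose character has a
finite $\IA_n$--orbit. Magnus showed that $\IA_n$ is finitely generated, so
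the stabilizer of this character contains a finite-index subgroup
$\Gamma_0<\IA_n$ that is normal in $\Aut(\F_n)$. The roots of unity in
Lemma~\ref{lem:FP} have degree at most $d$ over a fixed finitely generated
field, so their orders all divide some integer $M$.

\begin{defn}
Let $\mathcal R$ be the set of representations
$\sigma\colon\F_n\to\GL_d(\C)$ such that
\begin{enumerate}
\item the character of $\sigma$ is fixed by $\Gamma_0$, and
\item $\sigma(w)^M$ is unipotent whenever $A$ is a proper free factor and
$w\in[A,A]$.
\end{enumerate}
Let $\mathcal R_0\subset\mathcal R$ be the subset on which every
$\sigma(x_i)$ is quasi-unipotent.
\end{defn}

The set $\mathcal R$ is Zariski closed and $\Aut(\F_n)$--invariant, and it
contains $\rho$. Given $\sigma\in\mathcal R$ and a proper free factor $A$,
let $H$ be the Zariski closure of $\sigma(A)$. Then $[H,H]$ is the closure
of $\sigma([A,A])$, so all of its elements are quasi-unipotent. The
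commutative group $H/[H,H]$ is the product of a unipotent group and a
diagonalizable group $\Delta$. By the Jordan decomposition,
\begin{equation}\label{eq:torsion}
h\in H\text{ is quasi-unipotent}\iff
\text{its image in $\Delta$ has finite order.}
\end{equation}

\begin{lem}\label{lem:R0}
The semisimplification of each $\sigma\in\mathcal R_0$ has finite image.
\end{lem}

\begin{proof}
By \eqref{eq:torsion}, the quasi-unipotent elements of $\sigma(A)$ form a
subgroup. Applying this to $A_1$, and then to $A_2$, shows that $\sigma$ is
quasi-unipotent on both. Since $P_n<\IA_n$, the $P_n$--orbit of its
character is finite. Now use Proposition~\ref{prop:finite}.
\end{proof}

\begin{lem}\label{lem:torus}
Suppose $a$ and $b$ generate a Zariski dense subgroup of a complex
diagonalizable group $\Delta$. Then the Zariski closure $O$ of the
$\GL_2(\Z)$--orbit of $(a,b)$ is a union of components of $\Delta^2$.
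\end{lem}

\begin{proof}
If $(a',b')\in O$, then $O$ contains the pairs obtained by multiplying
either coordinate by any element in the closure of the group generated by
the other. Let $S$ be the identity component of the closure of
$\langle b\rangle$. Choose $c\in S$ outside the countably many proper
subvarieties $\{\phi(ac)=1\}$, where $\phi$ ranges over the characters of
$\Delta$ that are nontrivial on $S$. A character that kills $ac$ then kills
$S$ and $a$, so it has finite order. Thus the closure of
$\langle ac\rangle$ contains the identity component $\Delta^0$, and
$\{ac\}\times b\Delta^0\subset O$.

For very general $b'\in b\Delta^0$, the closure of $\langle b'\rangle$ also
contains $\Delta^0$. Hence $a\Delta^0\times b\Delta^0\subset O$. The same
holds at every point of the orbit.
\end{proof}

\begin{lem}\label{lem:dense}
The set $\mathcal R_0$ is Zariski dense in $\mathcal R$.
\end{lem}

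\begin{proof}
Take $\sigma\in\mathcal R$ and $A=\langle x_i,x_{i+1}\rangle$, with $H$ and
$\Delta$ as above. Let $Z\subset H^2$ be the closure of the
$\Aut(A)$--orbit of $(\sigma(x_i),\sigma(x_{i+1}))$. Keeping the other
generators fixed, we view $Z$ as a subset of $\mathcal R$.

The irreducible components of $Z$ are permuted transitively by $\Aut(A)$.
By Lemma~\ref{lem:torus}, each of them dominates a component of $\Delta^2$.
Torsion points are dense in $\Delta^2$, so their preimages are dense in
$Z$. By \eqref{eq:torsion}, $\sigma$ is therefore in the closure of a set
of points of $\mathcal R$ at which $x_i$ and $x_{i+1}$ are quasi-unipotent
and the other generators are unchanged. Apply this for $i=1,\dots,n-1$ in
turn.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (2)]
By Jordan's theorem there is an integer $J\ge1$, depending only on $d$,
such that $J$th powers commute in every finite subgroup of $\GL_d(\C)$. By
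Lemma~\ref{lem:R0}, each $\sigma\in\mathcal R_0$ satisfies
\[
\tr\sigma([a^J,b^J]\,w)=\tr\sigma(w)\quad\text{for all }a,b,w\in\F_n .
\]
By Lemma~\ref{lem:dense}, so does $\rho$. As $\rho$ is semisimple, the
trace form is nondegenerate on the algebra it spans. Hence
$\rho([a^J,b^J])=1$.

It follows that $J$th powers commute in the Zariski closure $G$ of
$\rho(\F_n)$. They fill a neighborhood of the identity in $G$, so the
identity component of $G$ is abelian.
\end{proof}

\begin{proof}[Proof of the Corollary]
Induce the given representation from $\Gamma$ to $\IA_n$, and restrict it
to $\Inn(\F_n)\cong\F_n$. The resulting character is fixed by $\IA_n$. By
part~(2) its semisimplification is virtually abelian, so the image of
$\Inn(\F_n)$ is virtually solvable. On $\Gamma\cap\Inn(\F_n)$, the original
representation is a summand of the induced one.
\end{proof}

\begin{rem}
It is natural to ask for a common extension of the two parts. Is almost
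every character, for an $\IA_n$--invariant probability measure, built from
unitary and virtually abelian ones? The approximation in
Lemma~\ref{lem:dense} does not carry measures with it, and we leave this
open.
\end{rem}

\end{document}
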